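\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\CP}{\mathbb{C}P^2}
\newcommand{\bCP}{\overline{\mathbb{C}P^2}}
\newcommand{\dd}{\mathrm d}
\newcommand{\K}{\mathcal K}
\newcommand{\id}{\operatorname{id}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\scal}{\operatorname{scal}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ch}{\operatorname{ch}_2}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
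\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\title{Area-rigid metrics on simply-connected four-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{53C21, 53C23, 53C24, 53C27}

\begin{document}

\begin{abstract}
A Riemannian metric is area-rigid, in the sense of Gromov, if no other metric has both areas and scalar curvature at least as large. We prove that every connected sum of copies of $\CP$, $\bCP$, and $\Sp^2\times\Sp^2$ carries an open set of area-rigid metrics with positive scalar curvature. Up to homeomorphism, these are all the closed simply-connected $4$-manifolds with positive scalar curvature. The proof uses Dirac operators with potentials that are controlled by areas alone, and which allow the relevant spinor to change chirality along a neck.
\end{abstract}

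\maketitle

\section{Introduction}

Positive scalar curvature passes to connected sums \cite{GL,SY}, so it occurs on a great variety of manifolds. Sharp comparison theorems for it are known on far fewer. A metric $g_0$ on a closed manifold $M$ is \emph{area-extremal} if every metric $g_1$ with
\begin{equation}\label{eq:comp}
\wedge^2g_1\succeq\wedge^2g_0\quad\text{and}\quad\scal(g_1)\geq\scal(g_0)
\end{equation}
has $\scal(g_1)=\scal(g_0)$, and it is \emph{area-rigid} if $g_0$ is the only solution of \eqref{eq:comp}. Gromov \cite[Sec.~$5\frac49$]{G96}, \cite[Prob.~C]{G18} posed the problem of deciding which manifolds admit extremal or rigid metrics. In particular, he asked whether every closed manifold with $\scal\geq0$ has an extremal metric, at least in the weaker sense where only competitors $g_1\succeq g_0$ are allowed.

The first area-rigid metrics were the round spheres of Llarull \cite{Ll}. After work of Min-Oo \cite{MO}, Goette and Semmelmann treated K\"ahler metrics with $\Ric\succ0$ \cite{GS1}, and metrics with nonnegative curvature operator on manifolds with $\chi\neq0$ \cite{GS2}. Odd-dimensional convex hypersurfaces and their products were added in \cite{LSW,LZ,FSS}. In dimension $4$, Bettiol and Goodman \cite{BG} found a criterion for metrics with $\sec\geq0$, which applies to an open set of metrics on $\CP$ and to Cheeger metrics on $\CP\#\CP$. All these examples have $\Ric\succeq0$. As far as we know, the only closed simply-connected $4$-manifolds known to carry area-rigid metrics were $\Sp^4$, $\CP\#\CP$, and the ten del Pezzo surfaces.

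In this paper, we solve Gromov's existence problem, up to homeomorphism, for simply-connected $4$-manifolds with $\scal\geq0$.

\subsection{Main results}
All manifolds are connected. A \emph{competitor} for a closed oriented Riemannian $4$-manifold $(M,g)$ is a smooth map $f\colon(N,g_N)\to(M,g)$ of nonzero degree from another such manifold, which is \emph{spin}, i.e., $f^*w_2(M)=w_2(N)$, and satisfies
\[
\wedge^2g_N\succeq f^*\wedge^2g\quad\text{and}\quad\scal(g_N)\geq\scal(g)\circ f.
\]

\begin{mainthm}\label{thm:A}
Let $M$ be a connected sum of any finite number of copies of $\CP$, $\bCP$, and $\Sp^2\times\Sp^2$. There is a nonempty $C^2$-open set of metrics $g$ on $M$ with $\scal(g)>0$ such that every competitor for $(M,g)$ is an isometry. In particular, these metrics are area-rigid.
\end{mainthm}

By Gromov's Betti number bound \cite{G81}, all but finitely many of these manifolds have no metric with $\sec\geq0$. The open sets we construct contain metrics whose Ricci curvature is negative somewhere. Together with the theorems of Donaldson and Freedman, Theorem~\ref{thm:A} gives the following classification.

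\begin{maincor}\label{cor:B}
For a closed simply-connected smooth $4$-manifold $M$, the following are equivalent:
\begin{enumerate}
\item[(i)] $M$ is homeomorphic to a manifold with an area-rigid metric with $\scal\geq0$;
\item[(ii)] $M$ is homeomorphic to a manifold with $\scal>0$;
\item[(iii)] $M$ is not spin, or has zero signature.
\end{enumerate}
Moreover, every closed simply-connected $4$-manifold with $\scal\geq0$ is homeomorphic to one that has an area-extremal metric with $\scal\geq0$.
\end{maincor}

We make no claim about exotic smooth structures on these connected sums; to our knowledge, it is open whether any of them admits $\scal>0$.

One ingredient in the proof is a criterion of independent interest. Given conformal metrics $g$ and $\hat g=e^{2u}g$ on an oriented $4$-manifold, let $\hat R$ be $e^{2u}$ times the curvature operator of $\hat g$. Let $\hat s$, $\widehat\Ric_0$, and $\hat W^\pm$ be the scalar curvature, traceless Ricci tensor, and Weyl components of $\hat R$. Set
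\begin{equation}\label{eq:mu}
A^\pm=\hat W^\pm+\tfrac1{12}\hat s\,\id,\qquad \mu=\tfrac14\hat s+3\Delta_gu-\big|\widehat\Ric_0\big|,
\end{equation}
where $\Delta=\dv\nabla$, and norms of endomorphisms are operator norms.

\begin{mainthm}\label{thm:C}
Let $(M^4,g)$ be closed, oriented, and simply-connected. If $A^+\succeq0$ and $\mu\geq0$ for some function $u$, then $g$ is area-extremal. If also $\mu>0$ on a dense set, then $g$ is area-rigid.
\end{mainthm}

For $u=0$, the hypotheses are $W^++\frac{\scal}{12}\succeq0$ and $0\preceq\Ric\preceq\frac{\scal}2g$. This case already contains \cite[Thm.~A]{BG}, as well as simply-connected K\"ahler surfaces with $\Ric\succeq0$. The closest earlier result with a conformal factor is due to Wang and Xie \cite{WX}, who prove scalar-mean rigidity for certain manifolds with boundary that are conformal to ones with nonnegative curvature operator.

Theorem~\ref{thm:C} does not suffice for Theorem~\ref{thm:A}. Indeed, $A^+\succeq0$ makes every self-dual harmonic $2$-form parallel for $\hat g$, which rules out, e.g., $(\Sp^2\times\Sp^2)\#(\Sp^2\times\Sp^2)$ with either orientation.

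\subsection{Outline of proofs}
As in \cite{Ll,GS2,BG}, we use a Dirac operator on $N$ twisted with a bundle pulled back from $M$. Adding a potential to such an operator is a familiar device: see the conformal connections of Hijazi \cite{Hi}, the connections built from a $2$-form by Gibbons and Hull \cite{GH}, and the Callias operators of Cecchini and Zeidler \cite{CZ}. However, the derivative of a pulled-back \emph{function} is not controlled by a bound on areas. Our potentials are pullbacks of \emph{forms of positive degree}. Their contribution to the Weitzenb\"ock formula involves only $\wedge^2\dd f$, $\wedge^3\dd f$, and $\wedge^4\dd f$. Rigidity is thereby reduced to a pointwise inequality on $M$ and an index count (Sections~\ref{sec:point} and~\ref{sec:rigid}).

The main step is in Section~\ref{sec:neck}. On a long conical neck, we construct a potential that interpolates between the proof of Theorem~\ref{thm:C} for one orientation and its proof for the other, keeping the inequality sharp. Thus we may use $A^+\succ0$ on some pieces of $M$ and $A^-\succ0$ on the others. In Section~\ref{sec:sum}, we attach such pieces to a punctured sphere, following the pattern of Perelman's construction for $\Ric\succ0$ \cite{Pe}. The pieces are conformal to the Burns metric, the Eguchi--Hanson metric, and an orbifold metric of LeBrun.

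\section{Preliminaries}\label{sec:prelim}

In this section, we set up notation and derive the Weitzenb\"ock formula used throughout. Our reference for spin geometry is \cite{LM}.

\subsection{Linear algebra}
Let $l\colon W\to V$ be a linear map between oriented Euclidean $4$-spaces. There are oriented orthonormal bases $e_0,\dots,e_3$ and $\epsilon_0,\dots,\epsilon_3$ with $l(e_i)=\lambda_i\epsilon_i$ and $\lambda_i\in\R$. The map $l$ is \emph{area-nonincreasing} if $|\lambda_i\lambda_j|\leq1$ for $i\neq j$. In that case, $\wedge^2l$, $\wedge^3l$, and $\wedge^4l$ all have norm at most $1$.

If moreover $d=\det l\geq\frac12$, we may take all $\lambda_i>0$. Then $\lambda_i\lambda_j\in[d,1]$, and so $\lambda_i^2=(\lambda_i\lambda_j)(\lambda_i\lambda_k)/(\lambda_j\lambda_k)\in[d^2,1/d]$. Hence there is an oriented isometry $l_0$ with
\begin{equation}\label{eq:polar}
|l-l_0|=O(1-\det l).
\end{equation}
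In particular, $\det l<1$ unless $l$ is an isometry.

\subsection{Twisted spinors}
We identify vectors with covectors, and forms with elements of the Clifford algebra, where $v\cdot v=-|v|^2$. The element $\omega=-e_0e_1e_2e_3$ acts as $\pm1$ on the half-spinors $S^\pm$. A unit element of $\wedge^2_\pm$ acts as $\sqrt2$ times a unitary map on $S^\pm$, and as zero on $S^\mp$. The spinor bundles $S(g)$ and $S(\hat g)$ of conformal metrics are identified as Hermitian bundles, and their connections are related by
\begin{equation}\label{eq:confconn}
\hat\nabla_v=\nabla_v-\tfrac12v\cdot\nabla u\cdot{}-\tfrac12\langle v,\nabla u\rangle.
\end{equation}

If the oriented $4$-manifold $M$ is not spin, the transition functions of $S(g)$ satisfy the cocycle condition only up to signs. A \emph{twisting bundle} on $M$ is given by $\mathsf{SU}(2)$-valued transition functions with the same signs, together with a compatible connection. Examples are $S^\pm(\hat g)$, and $\ell\oplus\ell^{-1}$, where $\ell$ is a local square root of a line bundle with $c_1\equiv w_2(M)$. Over a region with a spin structure, twisting bundles are ordinary $\mathsf{SU}(2)$-bundles.

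Let $E=E^+\oplus E^-$ be a sum of two twisting bundles, and $f\colon N\to M$ a spin map. Then the bundle of even homomorphisms
\[
\mathcal S=\Hom(f^*E^+,S^+(g_N))\oplus\Hom(f^*E^-,S^-(g_N))
\]
is globally defined. The twisted Dirac operator $D=\sum_ie_i\nabla_i$ takes its sections to odd homomorphisms. Given an $\End(E)$-valued form $\sum\alpha\otimes\Phi$ at $q\in M$ and a linear map $l\colon W\to T_qM$, we write
\[
\cl_l\Big(\sum\alpha\otimes\Phi\Big)\psi=\sum(l^*\alpha)\cdot\psi\circ\Phi,\qquad\psi\in\Hom(E_q,S(W)).
\]
If $R^E$ is the curvature $2$-form of $E$, then \cite[Thm.~II.8.17]{LM} reads
\begin{equation}\label{eq:lich}
D^*D=\nabla^*\nabla+\tfrac14\scal(g_N)-\cl_{\dd f}(R^E).
\end{equation}
For $E=S(\hat g)$, with $\xi$ running over an orthonormal basis of $\wedge^2W$, we have
\begin{equation}\label{eq:curvterm}
-\cl_l(R^E)\psi=\tfrac12\sum_\xi\xi\cdot\psi\circ\hat R\big(\wedge^2l\,(\xi)\big).
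\end{equation}

\subsection{A modified Weitzenb\"ock formula}
Let $C=(C_i)$ be a $1$-form on $N$ with values in the Hermitian endomorphisms of $\mathcal S$. Put $\gamma C=\sum_ie_iC_i$ and
\[
\nabla^C_i=\nabla_i+C_i+\tfrac13e_i\,\gamma C,\qquad
D_C=\sum_ie_i\nabla_i^C=D-\tfrac13\gamma C,
\]
\[
Q(C)=\sum_iC_i^2-\tfrac13(\gamma C)^*\gamma C.
\]

\begin{lemma}
Every section $\psi$ of $\mathcal S$ satisfies
\begin{equation}\label{eq:pointwise}
|\nabla^C\psi|^2-|D_C\psi|^2=|\nabla\psi|^2-|D\psi|^2+\dv\langle C\psi,\psi\rangle-\big\langle(\dv C-Q(C))\psi,\psi\big\rangle.
\end{equation}
Consequently,
\begin{equation}\label{eq:weitz}
D_C^*D_C=(\nabla^C)^*\nabla^C+\tfrac14\scal(g_N)-\cl_{\dd f}(R^E)+\dv C-Q(C).
\end{equation}
\end{lemma}

\begin{proof}
Expand the left side of \eqref{eq:pointwise}, using that each $e_i$ is skew-Hermitian. The two multiples of $\operatorname{Re}\langle D\psi,\gamma C\psi\rangle$ cancel, so the part linear in $C$ is
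\[
2\operatorname{Re}\sum_i\langle\nabla_i\psi,C_i\psi\rangle=\dv\langle C\psi,\psi\rangle-\langle(\dv C)\psi,\psi\rangle.
\]
The quadratic part is $\sum_i|C_i\psi|^2+(-\frac23+\frac49-\frac19)|\gamma C\psi|^2$. This proves \eqref{eq:pointwise}. Integrating it for compactly supported $\psi$ and using \eqref{eq:lich} gives \eqref{eq:weitz}.
\end{proof}

\section{Pointwise inequalities}\label{sec:point}

In this section, we choose $C$ so that the zeroth order term in \eqref{eq:weitz} is controlled by areas, and we estimate that term in two basic cases.

\begin{definition}
A \emph{Dirac datum} on $(M,g)$ consists of $E=E^+\oplus E^-$ as above and an $\End(E)$-valued form $\Omega=\sum\alpha\otimes\Phi$ with components of degrees $1$, $2$, and $3$. The endomorphisms $\Phi$ must be even and skew-Hermitian in degree $1$, odd and Hermitian in degree $2$, and even and Hermitian in degree $3$. For $l\colon W\to T_qM$, define operators on the even homomorphisms $\psi\colon E_q\to S(W)$ by
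\begin{align*}
C(l)_i\,\psi&=\sum(e_i\wedge l^*\alpha)\cdot\psi\circ\Phi,\\
\K(l)&=\tfrac14\scal(g)+\cl_l\big(\dd^\nabla\Omega-R^E\big)-Q(C(l)).
\end{align*}
The datum is \emph{admissible} if, for every $q$ and every area-nonincreasing $l$, we have $\K(l)\succeq0$, with $\K(l)\succ0$ unless $l$ is an isometry.
\end{definition}

Clifford multiplication by a $2$-form is skew-Hermitian, and by a $3$- or $4$-form is Hermitian. So each $C(l)_i$ is a Hermitian operator that preserves even homomorphisms. If $C=C(\dd f)$, then $\dv C=\cl_{\dd f}(\dd^\nabla\Omega)$, because $\sum_ie_i\wedge\nabla_i=\dd^\nabla$ commutes with pullback. Therefore \eqref{eq:weitz} becomes
\begin{equation}\label{eq:main}
D_C^*D_C=(\nabla^C)^*\nabla^C+\tfrac14\big(\scal(g_N)-\scal(g)\circ f\big)+\K(\dd f).
\end{equation}

An area-nonincreasing map can have arbitrarily large norm, and so $C(l)$ is unbounded if $\Omega$ has a component of degree $1$. This does not affect $\K$.

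\begin{lemma}\label{lem:minors}
The operator $Q(C(l))$ is a polynomial in the entries of $\wedge^2l$, $\wedge^3l$, and $\wedge^4l$, with coefficients quadratic in $\Omega$.
\end{lemma}

\begin{proof}
Write $C(l)=C'+C''$, where $C'$ comes from the degree $1$ part $\Omega'$ of $\Omega$. The claim is clear for $Q(C'')$. It remains to consider the terms involving $C'$. Polarizing $Q$, we see that the pairing of $C'$ with any Hermitian $\tilde C$ is the Hermitian part of
\[
\sum_i\tilde C_i\big(C'_i+\tfrac13e_i\,\gamma C'\big).
\]
For a $1$-form $v$, we have $\sum_je_j(e_j\wedge v)=-3v$ and $e_i\wedge v-e_iv=\langle e_i,v\rangle$. Hence $(C_i'+\frac13e_i\,\gamma C')\psi=\psi\circ\Omega'(le_i)$. If $\Omega'=\alpha'\otimes\Phi'$ and $\tilde C$ comes from $\alpha\otimes\Phi$, the displayed operator is therefore $\cl_l(\alpha'\wedge\alpha\otimes\Phi'\Phi)$. The form $\alpha'\wedge\alpha$ has degree at least $2$, and the claim follows by bilinearity.
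\end{proof}

\subsection{Split data}
A datum is \emph{split} if there are vector fields $X^\pm$ on $M$ with
\[
\Omega=\tfrac32\,\iota_{X^+}\!\vol\otimes\id_{E^+}-\tfrac32\,\iota_{X^-}\!\vol\otimes\id_{E^-}.
\]
We call $(E^\pm,X^\pm)$ its \emph{halves}. Define $X_l\in W$ by $\iota_{X_l}\!\vol=l^*(\iota_X\!\vol)$, so that $|X_l|\leq|X|$ if $l$ is area-nonincreasing. On $\Hom(E^\pm,S^\pm)$, the operator $C(l)_i$ is the scalar $-\frac32\langle X_l^\pm,e_i\rangle$. Thus $\K=\K^+\oplus\K^-$, where
\begin{equation}\label{eq:split}
\K^\pm(l)=\tfrac14\scal(g)-\cl_l(R^{E^\pm})-\tfrac32\big(\det l\,\dv X^\pm+|X^\pm_l|^2\big).
\end{equation}

Let $\|R^F\|$ be the minimum of $\sum_{i<j}|R^F(\epsilon_i,\epsilon_j)|$ over orthonormal frames. We say that a half $(F,X)$ is \emph{inert} if
\begin{equation}\label{eq:inert}
\tfrac14\scal(g)>\|R^F\|+\tfrac32\big(|\dv X|+|X|^2\big).
\end{equation}
For an inert half, \eqref{eq:split} is positive-definite for all area-nonincreasing $l$. The next estimate, in contrast, is sharp.

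\begin{lemma}\label{lem:sharp}
Let $\hat g=e^{2u}g$ satisfy $A^\pm\succeq0$, and let $(E^\pm,X^\pm)=(S^\pm(\hat g),\nabla u)$. Then every area-nonincreasing $l$ satisfies
\[
\K^\pm(l)\succeq\tfrac12(1-\det l)\,\mu.
\]
\end{lemma}

\begin{proof}
By reversing orientations, it is enough to treat the upper sign. Let $d=\det l$, and let $L_\pm\colon\wedge^2_+W\to\wedge^2_\pm T_qM$ be the components of $\wedge^2l$. In the standard bases, $L_\pm$ is diagonal, with entries $\frac12(x\pm y)$, where $x=\lambda_0\lambda_i$, $y=\lambda_j\lambda_k$, and $\{i,j,k\}=\{1,2,3\}$. Since $xy=d$ and
\[
(1\pm xy)^2-(x\pm y)^2=(1-x^2)(1-y^2)\geq0,
\]
we have $|L_\pm|\leq\frac12(1\pm d)$.

Let $B\colon\wedge^2_-\to\wedge^2_+$ be the off-diagonal block of $\hat R$. Let $r_0,\dots,r_3$ be the eigenvalues of $\widehat\Ric_0$, with $|r_0|$ largest. The singular values of $B$ are $\frac12|r_0+r_j|$, $j=1,2,3$, so its trace norm is $\|B\|_1=|r_0|$. Also, $\|A^+\|_1=\operatorname{tr}A^+=\hat s/4$. Only self-dual parts contribute to \eqref{eq:curvterm}, so a singular value decomposition of $A^+L_++BL_-$ gives
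\[
|\cl_l(R^{E^+})|\leq\|A^+L_++BL_-\|_1\leq\tfrac18(1+d)\,\hat s+\tfrac12(1-d)\big|\widehat\Ric_0\big|.
\]
Insert this in \eqref{eq:split}, and use $\scal(g)=\hat s+6\Delta u+6|\nabla u|^2$.
\end{proof}

\begin{definition}
We call $(g,\hat g)$ a \emph{$\pm$-pair} if $A^\pm\succ0$ and $\mu>0$.
\end{definition}

Taking $l=0$ in Lemma~\ref{lem:sharp} shows that such a pair has $\scal(g)>0$. The lemma also yields our basic supply of admissible data:
\begin{equation}\label{eq:supply}
\begin{gathered}
\text{if $(g,\hat g)$ is a $\pm$-pair, a split datum with $(E^\pm,X^\pm)=(S^\pm(\hat g),\nabla u)$}\\
\text{and with $(E^\mp,X^\mp)$ inert is admissible.}
\end{gathered}
\end{equation}

\subsection{Cones}\label{sec:cones}
Let $\Sigma$ be the unit round $\Sp^3$ or $\R P^3$. On $\R\times\Sigma$, consider the cone metrics
\[
g_c=e^{2ct}(\dd t^2+g_\Sigma),\qquad0<c\leq1.
\]
The metric $g_1$ is flat. Translations in $t$ are homotheties, and \emph{in pointwise statements on cones we rescale $g$ so that $|\dd t|=1$ at the given point}. For $g=g_c$ and $\hat g=g_a$, we have
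\[
u=(a-c)t,\qquad\scal(g)=6(1-c^2),\qquad\Delta t=2c,
\]
and $\hat R$ is $1-a^2$ times the projection onto $\wedge^2T\Sigma$. Hence
\begin{equation}\label{eq:cone}
A^\pm=\tfrac12(1-a^2)\id,\qquad\mu=6c(a-c).
\end{equation}
So $(g_c,g_a)$ is both a $+$-pair and a $-$-pair when $0<c<a<1$. Furthermore, $\|R^{S^\pm(g_a)}\|\leq\frac32(1-a^2)$, and \eqref{eq:inert} shows that, with respect to $g_c$,
\begin{equation}\label{eq:coneinert}
(S^\pm(g_a),x\nabla t)\text{ is inert if }x\geq0\text{ and }c+x<a\leq1.
\end{equation}

These inequalities are strict. They therefore persist if the parameters vary with $t$ in a compact part of the allowed range, with sufficiently small derivatives, provided $ct$ and $at$ are replaced with $\int c\,\dd t$ and $\int a\,\dd t$. We refer to this as \emph{slow variation}.

\section{Extremality and rigidity on closed 4-manifolds}\label{sec:rigid}

In this section, we show that admissible data of positive index give rigidity, and we prove Theorem~\ref{thm:C}.

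\subsection{Index theory}
For a twisting bundle $F$, let $\ch(F)$ be the integral of the degree $4$ part of its Chern character form. On a closed manifold, $\ch(S^\pm)=\frac14(3\sigma\pm2\chi)$. By the Atiyah--Singer Index Theorem, the Dirac operator on $\Hom(f^*F,S^\pm(g_N))$ has index
\begin{equation}\label{eq:index}
\pm\big(\deg(f)\ch(F)-\tfrac14\sigma(N)\big),
\end{equation}
cf.~\cite[Sec.~4.1]{BG}. As $D_C-D$ has order zero, it follows that
\begin{equation}\label{eq:index2}
\operatorname{ind}D_C=\deg(f)\big(\ch(E^+)-\ch(E^-)\big).
\end{equation}

\subsection{Extremality and rigidity}

\begin{theorem}\label{thm:criterion}
If a closed oriented $(M^4,g)$ has an admissible Dirac datum with $\ch(E^+)>\ch(E^-)$, then every competitor is a Riemannian covering.
\end{theorem}

\begin{proof}
Orient $N$ so that $\deg(f)>0$. By \eqref{eq:index2}, there is a section $\psi\neq0$ with $D_C\psi=0$. The three terms on the right side of \eqref{eq:main} are nonnegative, so integration gives
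\[
\nabla^C\psi=0,\qquad\big(\scal(g_N)-\scal(g)\circ f\big)|\psi|^2=0,\qquad\langle\K(\dd f)\psi,\psi\rangle=0.
\]
Being parallel for a connection, $\psi$ has no zeros. Hence $\K(\dd f)$ is nowhere positive-definite, and $\dd f$ is an isometry at every point.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Take $f=\id$, and run the same argument on the single summand given by the half $(S^+(\hat g),\nabla u)$. Its index \eqref{eq:index} is $\frac12(\chi+\sigma)=1+b_+>0$. By Lemma~\ref{lem:sharp}, the scalar curvatures agree, and $(1-\det\dd f)\,\mu=0$. By \eqref{eq:polar}, the metrics agree wherever $\mu>0$.
\end{proof}

\section{Changing chirality along a neck}\label{sec:neck}

In this section, we connect the two kinds of data in \eqref{eq:supply}. Fix $0<c<a<1$, and put $b=a-c$, $u=bt$, $g=g_c$, and $\hat g=e^{2u}g$.

\begin{proposition}\label{prop:neck}
The cone $(\R\times\Sigma,g)$ has an admissible Dirac datum, with $E^\pm=S^\pm(e^{2v_\pm(t)}g)$ for some functions $v_\pm$, that is split for $\pm t\gg0$, with halves
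\[
(E^\pm,X^\pm)=(S^\pm(\hat g),\nabla u)\quad\text{and}\quad(E^\mp,X^\mp)=(S^\mp(g_1),0).
\]
\end{proposition}

\subsection{Invariant potentials}
Let $E=S(\hat g)$, and let $\epsilon_0,\dots,\epsilon_3$ be an oriented $g$-orthonormal frame with $\epsilon_0=\nabla t/|\nabla t|$. Each $\epsilon_i$ acts on $E$ as the corresponding $\hat g$-unit vector. For $l=\id$, the even homomorphisms $E\to S(g)$ form the complexification of the even Clifford algebra
\[
Z\oplus\wedge^2,\qquad Z=\operatorname{span}\{1,\omega\}.
\]
We normalize its inner product so that $|1|=1$. Define linear maps $z\mapsto\bar z$ and $J$ of $Z$ by $\bar1=1$, $\bar\omega=-\omega$, and $J1=\omega$, $J\omega=-1$.

For $I\subset\{1,2,3\}$, let $\epsilon_I$ be the ordered product of the $\epsilon_i$ with $i\in I$. The $\End(E)$-valued forms
\[
\Theta_m=\sum_{|I|=m}\epsilon_I\otimes(\epsilon_0\epsilon_I)^{-1}\quad(m=1,2,3),\qquad
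\Theta_*=\sum_{j=1}^3(\epsilon_0\wedge\epsilon_j)\otimes\epsilon_j\omega
\]
do not depend on the choice of $\epsilon_1,\epsilon_2,\epsilon_3$. For $y\in Z$, the forms $\Theta_1y$, $\Theta_2$, $\Theta_3y$, and $\Theta_*$ have the parity and symmetry required of a Dirac datum.

\begin{lemma}\label{lem:table}
For each of these four forms, $C=C(\id)$ acts on $z\in Z$ by $C_0z=Pz$ and $C_jz=\epsilon_j\epsilon_0\,Tz$, $j=1,2,3$, where:
\[
\begin{array}{c|cccc}
&\Theta_1y&\Theta_2&\Theta_3y&\Theta_*\\\hline
Pz&3yz&3\bar z&yz&0\\
Tz&-2yz&-\bar z&0&-2Jz
\end{array}
\]
\end{lemma}

\begin{proof}
Let $z'=z$ if $|I|$ is odd, and $z'=\bar z$ if $|I|=2$. The term of $\Theta_m$ indexed by $I$ contributes $\epsilon_0\epsilon_Iz(\epsilon_0\epsilon_I)^{-1}=z'$ to $C_0z$. It contributes $\epsilon_j\epsilon_Iz(\epsilon_0\epsilon_I)^{-1}=-\epsilon_j\epsilon_0z'$ to $C_jz$ if $j\notin I$, and nothing if $j\in I$. For $\Theta_*$, we have $C_0=0$ and
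\[
C_jz=\sum_{k\neq0,j}\epsilon_j\epsilon_0\epsilon_k\,z\,\epsilon_k\omega=-2\epsilon_j\epsilon_0\,\bar z\omega=-2\epsilon_j\epsilon_0Jz.\qedhere
\]
\end{proof}

Let $z_\beta=\cos\beta+\omega\sin\beta$ and $y_\beta=\frac12(1-\omega\sin2\beta)$. The orthogonal projection of $Z$ onto $z_\beta^\perp$ is $\Pi_\beta z=y_\beta z-\frac12\cos(2\beta)\,\bar z$. By Lemma~\ref{lem:table}, the form
\begin{equation}\label{eq:Xi}
\tfrac16\big(\Theta_1y_\beta+3\,\Theta_3y_\beta-\cos(2\beta)\,\Theta_2\big)
\end{equation}
has $P=\Pi_\beta$ and $T=-\frac13\Pi_\beta$. For $\beta=\pm\frac\pi4$, the element $y_\beta$ is the projection of $E$ onto $E^\mp$, and the form $\Theta_3y_\beta$ has $P=\Pi_\beta$ and $T=0$.

We concatenate the path \eqref{eq:Xi}, for $|\beta|\leq\frac\pi4$, with line segments ending at these last two forms. This gives a smooth path $(\beta_s,\Xi_s)$, $s\in[-1,1]$, constant near its endpoints, such that
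\begin{equation}\label{eq:path}
\Xi_s\text{ has }P=\Pi_{\beta_s}\text{ and }Tz_{\beta_s}=0,\qquad\Xi_{\pm1}=\Theta_3\,\tfrac12(1\mp\omega).
\end{equation}

\subsection{Proof of Proposition~\ref{prop:neck}}
We choose small constants $\kappa\gg\eta\gg\delta>0$, in this order. Let $\Omega^0$ be the split potential with $X^+=X^-=\nabla u$. On the region $|t|\leq1/\delta$, put $\beta(t)=\beta_{\delta t}$, and take $E=S(\hat g)$ with
\begin{equation}\label{eq:Omega}
\Omega=\Omega^0+|\dd t|\big(\eta\,\Xi_{\delta t}+\tfrac12\beta'(t)\,\Theta_*\big).
\end{equation}
The last term will rotate a parallel section from one chirality to the other. The middle term supplies the positivity that absorbs the resulting errors.

In Steps 1--3, we allow $g$ to be any metric that is $\delta$-close to $g_c$ in $C^2$, after rescaling as in Section~\ref{sec:cones}. Here $u=bt$ is kept fixed, while $\hat g=e^{2u}g$ and the forms $\Theta$ are defined using $g$. This generality is needed for the openness in Theorem~\ref{thm:A}.

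\smallskip\noindent\emph{Step 1: $\K(\id)z_\beta=0$.}
Take $f=\id$, and let $C^0$ and $C$ correspond to $\Omega^0$ and $\Omega$. Then
\[
\nabla^{C^0}_v=\nabla_v-\tfrac12v\cdot\nabla u\cdot{}-\tfrac32\langle v,\nabla u\rangle.
\]
By \eqref{eq:confconn}, a constant $z\in Z$, viewed as a section of $\Hom(S(\hat g),S(g))$, satisfies $\nabla_vz=\frac12(v\cdot\nabla u+\langle v,\nabla u\rangle)z$. Therefore $e^uz$ is $\nabla^{C^0}$-parallel, and $\psi=e^uz_{\beta(t)}$ satisfies $\nabla^{C^0}\psi=\dd\beta\otimes J\psi$.

By \eqref{eq:path}, the part of $C$ coming from $\Xi$ annihilates $\psi$. Let $\nu=\dd\beta(\epsilon_0)$. By Lemma~\ref{lem:table}, the part $\tilde C$ coming from $\Theta_*$ satisfies
\[
\tilde C_0\psi=0,\qquad\tilde C_j\psi=-\nu\,\epsilon_j\epsilon_0J\psi,\qquad\gamma\tilde C\psi=3\nu\,\epsilon_0J\psi.
\]
Thus $(\tilde C_i+\frac13\epsilon_i\,\gamma\tilde C)\psi$ equals $-\nu J\psi$ for $i=0$, and vanishes otherwise. Hence $\nabla^C\psi=0$, and so $D_C\psi=0$. The identity \eqref{eq:main} now gives $\K(\id)\psi=0$.

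\smallskip\noindent\emph{Step 2: the estimate at isometries.}
By \eqref{eq:curvterm} and \eqref{eq:split}, the operator associated with $\Omega^0$ on the exact cone is
\begin{equation}\label{eq:K0}
\K_0(l)=\frac{1-a^2}2\sum_{1\leq j<k\leq3}\big(1-U_{jk}(l)\big)+3bc\,(1-\det l)+\tfrac32b^2\big(1-|l^*\epsilon_{123}|^2\big),
\end{equation}
where $U_{jk}(l)\psi=l^*(\epsilon_j\wedge\epsilon_k)\cdot\psi\circ(\epsilon_j\epsilon_k)^{-1}$. For a perturbed metric, we define $\K_0$ by the same formula. If $l$ is area-nonincreasing, then $|U_{jk}(l)|\leq1$, and so
\begin{equation}\label{eq:K0lower}
\K_0(l)\succeq3bc\,(1-\det l).
\end{equation}
The operator $\K_0(\id)$ vanishes on $Z$. It equals $2(1-a^2)$ on $\wedge^2$, since each basis element of $\wedge^2$ anticommutes with exactly two of the three $\epsilon_j\epsilon_k$.

By Lemma~\ref{lem:minors}, the difference $\K(l)-\K_0(l)$ is a polynomial in the entries of $\wedge^2l$, $\wedge^3l$, and $\wedge^4l$, with coefficients $O(\eta+\delta)$. We claim that, for unit $z\in Z$,
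\begin{equation}\label{eq:gain}
\big\langle(\K(\id)-\K_0(\id))z,z\big\rangle=2a\eta\,\langle\Pi_\beta z,z\rangle+O(\eta^2+\delta).
\end{equation}
At the cost of an error $O(\delta)$, we may assume that the cone is exact and that the parameter $s$ is constant. Apply \eqref{eq:pointwise} to $\psi=e^uz$, once with $C$ and once with $C^0$, and subtract. Since $\nabla^{C^0}\psi=0$, the left sides are $O(\eta^2)|\psi|^2$, so
\[
\big\langle(\K(\id)-\K_0(\id))\psi,\psi\big\rangle=\dv\big\langle(C-C^0)\psi,\psi\big\rangle+O(\eta^2)|\psi|^2.
\]
As $\epsilon_j\epsilon_0Z$ is orthogonal to $Z$, the vector field on the right is $\eta\langle\Pi_\beta z,z\rangle e^{2u}\nabla t$. Finally, $\dv(e^{2u}\nabla t)=(2b+2c)e^{2u}=2ae^{2u}$, which proves \eqref{eq:gain}.

Now let
\[
H(l)=\kappa\,\K_0(l)+\big(\K(l)-\K_0(l)\big).
\]
By Step 1, the Hermitian operator $H(\id)$ annihilates $z_\beta$. On the orthogonal complement $\C Jz_\beta\oplus\wedge^2_\C$, it has the block form
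\[
\begin{pmatrix}
2a\eta+O(\eta^2+\delta)&O(\eta+\delta)\\
O(\eta+\delta)&2\kappa(1-a^2)+O(\eta+\delta)
\end{pmatrix}.
\]
This matrix is positive-definite for $\delta\ll\eta\ll\kappa$. Hence $H(\id)\succeq0$. Equivalently, $H(l_0)\succeq0$ for every oriented isometry $l_0$.

\smallskip\noindent\emph{Step 3: the estimate for all $l$.}
Let $l$ be area-nonincreasing. The polynomial $H$ has coefficients $O(\kappa)$, and its variables are bounded by $1$. If $\det l\leq\frac12$, this gives $|H(l)|\leq K\kappa(1-\det l)$, with $K$ independent of $\kappa$, $\eta$, and $\delta$. If $\det l\geq\frac12$, then \eqref{eq:polar} gives $|H(l)-H(l_0)|\leq K\kappa(1-\det l)$. In both cases, Step 2 and \eqref{eq:K0lower} yield
\[
\K(l)=(1-\kappa)\K_0(l)+H(l)\succeq\big(3bc(1-\kappa)-K\kappa\big)(1-\det l).
\]
So \eqref{eq:Omega} is admissible if $\kappa$ is small.

\smallskip\noindent\emph{Step 4: the two ends.}
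Let $g=g_c$. By \eqref{eq:path}, the datum \eqref{eq:Omega} is split near $t=\pm1/\delta$, with
\[
X^\pm=\nabla u,\qquad X^\mp=\big(b-\tfrac23\eta\big)\nabla t.
\]
The half $(E^\mp,X^\mp)$ is inert, by \eqref{eq:coneinert}. For $\pm t\geq1/\delta$, we keep the half $(E^\pm,X^\pm)=(S^\pm(\hat g),\nabla u)$. We slowly vary the parameters of the inert half along the segment from $(a,b-\frac23\eta)$ to $(1,0)$. It remains inert, so the datum is admissible by \eqref{eq:supply}. \qed

\section{Connected sums}\label{sec:sum}

In this section, we construct pairs with conical ends, glue them, and compute the index.

\subsection{Conical ends}
An end of a pair $(g,\hat g)$ is \emph{conical of type $(c,a)$} if it is a half of $\R\times\Sigma$ on which $g$ and $\hat g$ are constant multiples of $g_c$ and $g_a$. It is \emph{asymptotically conical} if this holds up to relative errors that tend to $0$ in $C^2(\dd t^2+g_\Sigma)$. Types always satisfy $0<c<a<1$.

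To \emph{measure} a curvature quantity of $g$, such as $A^\pm$ or $\mu$, \emph{with} a conformal metric $h$ means to multiply it by the positive function $g/h$.

\begin{lemma}\label{lem:type}
An asymptotically conical end of a $+$-pair can be made conical of any prescribed type, by a change arbitrarily far out on that end which again gives a $+$-pair.
\end{lemma}

\begin{proof}
Cut off the errors in $g$ and in $u$ on an interval of length $1$. If this is done far enough out, then $A^+$ and $\mu$ stay close to the values \eqref{eq:cone}. Then vary $(c,a)$ slowly.
\end{proof}

\begin{lemma}\label{lem:puncture}
Let $(g,\hat g)$ be a $+$-pair near a smooth point $q$, or near an orbifold point $q$ modeled on $\R^4/\pm1$. It can be changed in an arbitrarily small neighborhood of $q$ into a $+$-pair on the complement of $q$, with an asymptotically conical end on which $t\to-\infty$.
\end{lemma}

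\begin{proof}
Let $r$ be the $g$-distance to $q$, and let $\phi$ be $\log r$ times a fixed cutoff function that equals $1$ near $q$. The pair $(e^{-4\delta\phi}g,e^{-2\delta\phi}\hat g)$ is asymptotically conical of type $(1-2\delta,1-\delta)$, with $t=\log r$.

Measure everything with $g$. Away from $q$, the quantities $\hat R$ and $\Delta u$ change by $O(\delta)$. Where $\phi=\log r$, the formulas for a conformal change show that each is the sum of its old value, its value on the exact cone, and an error $O(\delta/r)$. Both $\mu$ and the least eigenvalue of $A^+$ are superadditive functions of $(\hat R,\Delta u)$. By \eqref{eq:cone}, both are therefore at least
\[
m+\frac{\delta}{2r^2}-\frac{K\delta}r\geq m-\frac{K^2\delta}2,
\]
for constants $m,K>0$ independent of $\delta$. This is positive for small $\delta$.
\end{proof}

\subsection{Building blocks}

\begin{lemma}\label{lem:ALE}
Let $(Y,h)$ be a complete scalar-flat $4$-orbifold with $W^+=0$ and one end, asymptotic to $g_1$ as $t\to+\infty$. Suppose that a smooth function $w>0$ is asymptotic to a multiple of $e^{-2t}$, in the same $C^2$ sense, and that
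\begin{equation}\label{eq:w}
-\frac98\,\frac{\Delta_hw}w>|\Ric(h)|.
\end{equation}
Then, for small $\varepsilon>0$, the metrics $(w^{3/4}h,w^\varepsilon h)$ form a $+$-pair, with an asymptotically conical end of type $(\frac14,1-\varepsilon)$.
\end{lemma}

\begin{proof}
Measure everything with $h$. For $\varepsilon=0$, we have
\[
\mu=-\frac32\frac{\Delta_h(w^{3/4})}{w^{3/4}}-|\Ric(h)|=-\frac98\frac{\Delta_hw}w+\frac9{32}|\nabla\log w|^2-|\Ric(h)|.
\]
This is positive, and is at least a positive multiple of $e^{-2t}$ on the end. Passing to $\varepsilon>0$ changes $\mu$ by $O(\varepsilon)$ on compact sets, and by $O(\varepsilon e^{-2t})$ on the end. So $\mu>0$ for small $\varepsilon$. Since $w^{\varepsilon/2}$ is strictly superharmonic, $\hat s>0$, and thus $A^+=\frac1{12}\hat s\,\id\succ0$.
\end{proof}

\begin{example}
Let $\sigma_1,\sigma_2,\sigma_3$ be an invariant orthonormal coframe of the unit $\Sp^3$, with $\dd\sigma_3=2\sigma_1\wedge\sigma_2$. For $k=1,2$, the metric
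\[
h_k=\frac{\dd r^2}{1-r^{-2k}}+r^2\big(\sigma_1^2+\sigma_2^2+(1-r^{-2k})\sigma_3^2\big),\qquad r\geq1,
\]
lives on the total space $Y_k$ of $\mathcal O(-k)\to\C P^1$. These are the Burns and Eguchi--Hanson metrics. Both are scalar-flat and K\"ahler, hence have $W^+=0$; see \cite{L88}. The eigenvalues of $\Ric(h_1)$ are $\pm2r^{-4}$, and $\Ric(h_2)=0$. On functions of $r$,
\begin{equation}\label{eq:lap}
\Delta\phi=r^{-3}\big(r^3(1-r^{-2k})\phi'\big)'.
\end{equation}
The function $w=r^{-2}$ has $-\Delta w/w=4kr^{-2k-2}$, so it satisfies \eqref{eq:w}.
\end{example}

\begin{example}
Let $z$ be the height function in the half-space model $g_H$ of hyperbolic $3$-space. Let $\varrho$ be the distance from a point at height $1$, and $\vartheta$ the angle with the upward direction there, so that $z^{-1}=\cosh\varrho-\sinh\varrho\cos\vartheta$. Let $V=\coth\varrho$, and let $\theta$ be a connection form on the circle bundle with $\dd\theta=*\dd V$. By LeBrun's hyperbolic ansatz \cite{L91},
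\[
h_0=z^2\big(Vg_H+V^{-1}\theta^2\big)
\]
is a scalar-flat K\"ahler metric, with Ricci form $-i\partial\bar\partial\log z^2=\pm\dd(\theta/V)$. Hence $\Ric(h_0)$ has eigenvalues $\pm V'(\varrho)/(zV)^2$.

The level sets of $\varrho$ are copies of $\R P^3$, and we may write $\theta=\pm2\sigma_3$ and $g_H=\dd\varrho^2+4\sinh^2\!\varrho\,(\sigma_1^2+\sigma_2^2)$. Using $\sqrt\varrho$ as radius shows that $\varrho=0$ is a smooth orbifold point modeled on $\R^4/\pm1$. The substitution $r^2=\coth\varrho$ gives
\[
h_0=4\,(r^2-\cos\vartheta)^{-2}\,h_2.
\]
The smooth function $r^2-\cos\vartheta$ on $Y_2$ vanishes at a single point $q$, and equals $2|x|^2+O(|x|^3)$ in normal coordinates there. So $h_0$ is complete on the orbifold $Y_0$ obtained from $Y_2\setminus\{q\}$ by adding the point $r=\infty$. Its end, at $q$, is asymptotically Euclidean. We orient $Y_0$ like $Y_2$, so that $W^+=0$.

The function
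\[
w=\frac{r^2-\cos\vartheta}{r^2+1}=\frac{e^{-\varrho}}z
\]
is smooth and positive on $Y_0$, and has the asymptotics required in Lemma~\ref{lem:ALE}. As $h_0$ and $h_2$ are both scalar-flat, conformal covariance of the Laplacian and \eqref{eq:lap} give, measuring with $h_2$,
\[
-\frac{\Delta_{h_0}w}w=-(r^2+1)\,\Delta_{h_2}\frac1{r^2+1}=\frac8{r^2(r^2+1)}\geq\frac4{r^4}=|\Ric(h_0)|.
\]
Measured with $h_0$, the two sides tend to $2$ and $1$ at the orbifold point. Thus \eqref{eq:w} holds on all of $Y_0$.
\end{example}

\begin{lemma}\label{lem:F}
For $k=1,2$, there is a twisting bundle $F_k$ on $Y_k$, flat outside a compact set, such that $(F_k,0)$ is inert for $g=r^{-3/2}h_k$ and $\ch(F_k)=-k/4$. With respect to the spin structure of $Y_2$, the holonomy of $F_2$ around the nontrivial loop in the end is $-1$.
\end{lemma}

\begin{proof}
The closed form $\varphi=\frac k2\dd(r^{-2}\sigma_3)$ is smooth on $Y_k$, and its integral over the zero section is $k\pi$. So it is the curvature of a local square root $\ell$ of a line bundle of degree $k$. Put $F_k=\ell\oplus\ell^{-1}$. In the natural $h_k$-orthonormal frame, $\varphi=kr^{-4}(\epsilon_1\wedge\epsilon_2-\epsilon_0\wedge\epsilon_3)$. Measuring with $h_k$, we have $\|R^{F_k}\|\leq2kr^{-4}$, while \eqref{eq:lap} gives
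\[
\tfrac14\scal(g)=-\tfrac32\,r^{3/4}\Delta(r^{-3/4})=\tfrac9{32}\big(5r^{-2}+(8k-5)r^{-2k-2}\big).
\]
This is at least $\frac94r^{-4}>2r^{-4}$ for $k=1$, and at least $\frac{9\sqrt{55}}{16}r^{-4}>4r^{-4}$ for $k=2$. So \eqref{eq:inert} holds.

Now cut off the function $r^{-2}$ in the definition of $\varphi$ on $[r_0,2r_0]$. The curvature remains $O(r^{-4})$, so \eqref{eq:inert} persists if $r_0$ is large. By Stokes' Theorem, the cutoff does not affect $\ch(F_k)=\frac1{4\pi^2}\int\varphi\wedge\varphi=-k/4$. The integral of $\varphi$ over a fiber of $Y_2$ is $\pm\pi$, which gives the holonomy.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:A}}
Let $M$ have $n$ summands, and fix a type $(c,a)$.

\smallskip\noindent\emph{The metric.}
The round $\Sp^4$ with $u=0$ is a $+$-pair. Puncture it at $n$ points using Lemma~\ref{lem:puncture}. Apply Lemma~\ref{lem:ALE} to $Y_0$, $Y_1$, and $Y_2$, and puncture $Y_0$ at its orbifold point. Make all ends conical of type $(c,a)$ by Lemma~\ref{lem:type}; on $Y_1$ and $Y_2$, do so in the region where $F_k$ is flat. These four pieces carry $+$-pairs. With the opposite orientation, $\overline{Y_1}$ and $\overline{Y_2}$ carry $-$-pairs.

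After rescaling $g$ and $\hat g$ by constants, an end with $t\to+\infty$ can be glued to an end with $t\to-\infty$ and the same cross-section, along an arbitrarily long conical neck. To each end of the punctured sphere, attach:
\begin{itemize}
\item a copy of $Y_1$, for a summand $\bCP$;
\item a copy of $\overline{Y_1}$, for a summand $\CP$;
\item a copy of the punctured $Y_0$, with $\overline{Y_2}$ attached to its other end by the identity of $\R P^3$, for a summand $\Sp^2\times\Sp^2$.
\end{itemize}
In the last case, the attached manifold is the double of the disk bundle of $\mathcal O(-2)$, minus a point. This double is an $\Sp^2$-bundle over $\Sp^2$ with even intersection form, hence is $\Sp^2\times\Sp^2$. We obtain metrics $g$ and $\hat g=e^{2u}g$ on $M$, with $\scal(g)>0$.

\smallskip\noindent\emph{The datum.}
On each piece, we use \eqref{eq:supply}. The inert half has $X=0$. Its bundle is $F_k$ on $Y_k$ and $\overline{Y_k}$, $k=1,2$. On the punctured $\Sp^4$ and $Y_0$, which are spin, it is the trivial flat bundle. Where these bundles are flat, \eqref{eq:inert} only requires $\scal(g)>0$. On each neck leading to $\overline{Y_1}$ or $\overline{Y_2}$, we insert the datum of Proposition~\ref{prop:neck}.

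We must check that the flat bundles match. This is automatic on necks with $\Sigma=\Sp^3$, which are simply-connected. On a neck with $\Sigma=\R P^3$, use the spin structure of the summand $\Sp^2\times\Sp^2$. The deck transformation $-1\in\mathsf{SO}(4)$ lifts to $\omega$ or to $-\omega$. So one of the flat bundles $S^\pm(g_1)$ has holonomy $1$, and the other has holonomy $-1$. On the simply-connected manifold $\overline{Y_2}$, the bundle $S^-(h_2)$ is flat, and $h_2$ is asymptotic to $g_1$. Thus $S^-(g_1)$ is trivial, and matches the inert bundle of $Y_0$. Then $S^+(g_1)$ has holonomy $-1$, and matches $F_2$. We conclude that $(M,g)$ has an admissible Dirac datum.

\smallskip\noindent\emph{The index.}
The numbers $\ch(E^\pm)$ do not depend on the connections. On each neck, $E^\pm$ is either flat or a half-spinor bundle of a metric $e^{2v(t)}g$. To compute, we change these metrics so that they are multiples of $g_1$ near the middle of each neck, and we cut $M$ there.

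The Chern--Weil integral of $S^+$ over a piece is the same for any two metrics that are asymptotic to $g_1$ on its ends, since the transgression terms vanish. For the punctured sphere, it equals $\ch(S^+)=1$, computed on $\Sp^4$. For $Y_k$, we may use $h_k$. Then $S^+$ is the sum of a square root of the canonical bundle and its inverse, and the Ricci form is anti-self-dual. So the integral is
\[
-\frac1{8\pi^2}\int_{Y_k}|\Ric(h_k)|^2\vol=
\begin{cases}
-\frac1{8\pi^2}\,\pi^2\int_1^\infty16\,r^{-5}\,\dd r=-\frac12,&k=0,\\[2pt]
-\frac1{8\pi^2}\,2\pi^2\int_1^\infty4\,r^{-5}\,\dd r=-\frac14,&k=1,\\[2pt]
0,&k=2.
\end{cases}
\]
Reversing the orientation exchanges $S^\pm$ and changes the sign of these integrals. With Lemma~\ref{lem:F}, the contributions of the pieces are:
\[
\begin{array}{c|ccccc}
&\Sp^4&Y_1&\overline{Y_1}&Y_0&\overline{Y_2}\\\hline
\ch(E^+)&1&-1/4&1/4&-1/2&1/2\\
\ch(E^-)&0&-1/4&1/4&0&0
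\end{array}
\]
The pieces $Y_0$ and $\overline{Y_2}$ always occur together. Hence $\ch(E^+)-\ch(E^-)=1$. By Theorem~\ref{thm:criterion}, every competitor is a Riemannian covering. As $M$ is simply-connected, it is an isometry.

\smallskip\noindent\emph{Openness.}
Let $g'$ be sufficiently $C^2$-close to $g$, and let $\hat g'=e^{2u}g'$. On each piece, $(g',\hat g')$ is again a pair of the same sign, and we use the half $(S^\pm(\hat g'),\nabla^{g'}u)$. On the regions $|t|\leq1/\delta$ of Section~\ref{sec:neck}, we use \eqref{eq:Omega} for $g'$, which is admissible by Steps 1--3. Near the boundary of such a region, this datum is split. Its inert half is $C^1$-close to the old one, under the natural identification of spinor bundles. We join the two with a fixed cutoff function, and keep the old inert half elsewhere. Since \eqref{eq:inert} is an open condition, this gives an admissible datum for $g'$ with the same index. \qed

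\begin{proof}[Proof of Corollary~\ref{cor:B}]
If $M$ is spin and $\sigma(M)\neq0$, then every metric with $\scal\geq0$ on a manifold homeomorphic to $M$ is scalar-flat, by the Lichnerowicz argument. Such a metric is area-extremal. It is not area-rigid, because it can be scaled up. Thus each of (i) and (ii) implies (iii), and the last assertion holds when (iii) fails.

If (iii) holds, then, by Donaldson's theorem \cite{Do} and the classification of indefinite unimodular forms, $M$ has the intersection form of one of the connected sums in Theorem~\ref{thm:A}, where the empty sum is $\Sp^4$. By Freedman's theorem \cite{Fr}, $M$ is homeomorphic to that sum. Theorem~\ref{thm:A} then gives (i), (ii), and the last assertion.
\end{proof}

\begin{thebibliography}{LSW}

\bibitem[BG]{BG} R.~G. Bettiol and M.~J. Goodman, \emph{Extremality and rigidity for scalar curvature in dimension four}, arXiv:2205.00543.

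\bibitem[CZ]{CZ} S.~Cecchini and R.~Zeidler, \emph{Scalar and mean curvature comparison via the Dirac operator}, Geom. Topol. \textbf{28} (2024), 1167--1212.

\bibitem[Do]{Do} S.~K. Donaldson, \emph{An application of gauge theory to four-dimensional topology}, J. Differential Geom. \textbf{18} (1983), 279--315.

\bibitem[Fr]{Fr} M.~H. Freedman, \emph{The topology of four-dimensional manifolds}, J. Differential Geom. \textbf{17} (1982), 357--453.

\bibitem[FSS]{FSS} G.~Frenck, T.~Schick, and L.~Sch\"onlinner, \emph{Scalar curvature rigidity for products of convex hypersurfaces and even dimensional manifolds}, arXiv:2607.09472.

\bibitem[GH]{GH} G.~W. Gibbons and C.~M. Hull, \emph{A Bogomolny bound for general relativity and solitons in $N=2$ supergravity}, Phys. Lett. B \textbf{109} (1982), 190--194.

\bibitem[GS1]{GS1} S.~Goette and U.~Semmelmann, \emph{$\mathrm{Spin}^c$ structures and scalar curvature estimates}, Ann. Global Anal. Geom. \textbf{20} (2001), 301--324.

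\bibitem[GS2]{GS2} S.~Goette and U.~Semmelmann, \emph{Scalar curvature estimates for compact symmetric spaces}, Differential Geom. Appl. \textbf{16} (2002), 65--78.

\bibitem[G1]{G81} M.~Gromov, \emph{Curvature, diameter and Betti numbers}, Comment. Math. Helv. \textbf{56} (1981), 179--195.

\bibitem[G2]{G96} M.~Gromov, \emph{Positive curvature, macroscopic dimension, spectral gaps and higher signatures}, Progr. Math. \textbf{132}, Birkh\"auser, 1996, 1--213.

\bibitem[G3]{G18} M.~Gromov, \emph{A dozen problems, questions and conjectures about positive scalar curvature}, arXiv:1710.05946.

\bibitem[GL]{GL} M.~Gromov and H.~B. Lawson, Jr., \emph{The classification of simply connected manifolds of positive scalar curvature}, Ann. of Math. \textbf{111} (1980), 423--434.

\bibitem[Hi]{Hi} O.~Hijazi, \emph{A conformal lower bound for the smallest eigenvalue of the Dirac operator and Killing spinors}, Comm. Math. Phys. \textbf{104} (1986), 151--162.

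\bibitem[LM]{LM} H.~B. Lawson, Jr. and M.-L. Michelsohn, \emph{Spin geometry}, Princeton University Press, 1989.

\bibitem[Le1]{L88} C.~LeBrun, \emph{Counter-examples to the generalized positive action conjecture}, Comm. Math. Phys. \textbf{118} (1988), 591--596.

\bibitem[Le2]{L91} C.~LeBrun, \emph{Explicit self-dual metrics on $\mathbb{CP}_2\#\cdots\#\mathbb{CP}_2$}, J. Differential Geom. \textbf{34} (1991), 223--253.

\bibitem[LSW]{LSW} Y.~Li, G.~Su, and X.~Wang, \emph{Spectral flow, Llarull's rigidity theorem in odd dimensions and its generalization}, arXiv:2306.06906.

\bibitem[Ll]{Ll} M.~Llarull, \emph{Sharp estimates and the Dirac operator}, Math. Ann. \textbf{310} (1998), 55--71.

\bibitem[LZ]{LZ} S.~Lockman and R.~Zeidler, \emph{Scalar curvature rigidity for products of convex hypersurfaces}, arXiv:2606.15710.

\bibitem[MO]{MO} M.~Min-Oo, \emph{Scalar curvature rigidity of certain symmetric spaces}, CRM Proc. Lecture Notes \textbf{15}, Amer. Math. Soc., 1998, 127--136.

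\bibitem[Pe]{Pe} G.~Perelman, \emph{Construction of manifolds of positive Ricci curvature with big volume and large Betti numbers}, Comparison Geometry, MSRI Publ. \textbf{30}, 1997, 157--163.

\bibitem[SY]{SY} R.~Schoen and S.-T. Yau, \emph{On the structure of manifolds with positive scalar curvature}, Manuscripta Math. \textbf{28} (1979), 159--183.

\bibitem[WX]{WX} J.~Wang and Z.~Xie, \emph{Scalar-mean rigidity beyond warped product spaces}, arXiv:2512.05769.

\end{thebibliography}

\end{document}
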